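\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nul}{Nul}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Index and nullity of the Hoffman-Meeks surfaces]{Index and nullity of the Hoffman-Meeks surfaces of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every genus $g\geqslant1$, each surface of the Hoffman-Meeks deformation family has index $2g+3$ and nullity $4$, and is therefore non degenerate in the sense of P\'erez and Ros. These values were known for the undeformed surfaces and in genus one. The proof rests on a formula for the index of a holomorphic map from a compact Riemann surface to the sphere. It also shows that in degree $d$ and genus $g$ this index is at most $2d+g-1$.
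\end{abstract}
\maketitle

\section*{Introduction}

By a theorem of D. Fischer-Colbrie \cite{F}, the index of a complete oriented minimal surface of finite total curvature in $\R^3$ depends only on its extended Gauss map $G$. It is the number $\Ind(G)$ of negative eigenvalues of the operator $L_G=-\Delta-|dG|^2$ on the compactified surface. The kernel of $L_G$ is the space of bounded Jacobi functions, and its dimension $\Nul(G)$ is called the nullity.

For the Costa-Hoffman-Meeks surface $M_g$ of genus $g$ \cite{HM}, the index is $2g+3$ and the nullity is $4$. S. Nayatani \cite{N1,N2} proved this for $g\leqslant37$, and F. Morabito \cite{Mo} removed the restriction on the genus.

The surface $M_g$ is the first member of a family $M_{g,x}$, $1\leqslant x<\infty$, of complete embedded minimal surfaces of genus $g$ with three ends. The family was found by D. Hoffman and W. H. Meeks and is described by Hoffman and H. Karcher in \cite[Theorem 3.3 and \S4]{HK}, where the first subscript is $g+1$. For $x>1$ the middle end is catenoidal and half of the symmetries are lost. The periods are then hypergeometric functions of $x$, instead of quotients of gamma functions. For $g=1$, O. Chodosh and D. Maximo \cite{CM} showed that the index is at least $4$ along the family, and E. Matinpour \cite{Ma} has recently proved that the index is $5$ and the nullity is $4$. For $g\geqslant2$ we know of no computation away from $x=1$.

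Here we treat all $g$ and all $x$. The works \cite{N1,Mo,Ma} find the nullity by solving the period equations for the branched minimal surfaces of S. Montiel and A. Ros \cite{MR} and of N. Ejiri and M. Kotani \cite{EK}. We use instead a formula (Proposition \ref{formula}) which expresses the index through the signature of a Hermitian form $h$ on a space of cohomology classes. It is then enough to know the sign of $h$ on at most one class for each character of the rotation group of the surface. The argument does not use the known cases.

Several ingredients have antecedents. The $\db$-equation behind the formula is that of Ejiri and M. Micallef \cite{EM}. The signature of a Hermitian form built from periods was used by Ejiri and T. Shoda \cite{ES} to compute indices of triply periodic surfaces. Our lower bound by nodal domains is the argument of J. Choe \cite{C}, applied to each character. M. Karpukhin and M. Schulz \cite{KS} combine such a lower bound with an equivariant version of \cite{EM} for minimal surfaces in the ball and in the three-sphere.

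We prove the following results, in which the ends of $M_{g,x}$ are horizontal and $X$ is the position vector.

\begin{theorem}\label{index}
For every $g\geqslant1$ and every $x\geqslant1$, the index of $M_{g,x}$ is $2g+3$.
\end{theorem}

\begin{theorem}\label{nullity}
For every $g\geqslant1$ and every $x\geqslant1$, the nullity of $M_{g,x}$ is $4$. The three components of $G$ and the function $(e_3\times X)\cdot G$ form a basis of the bounded Jacobi functions.
\end{theorem}

\begin{corollary}\label{nondeg}
All the surfaces $M_{g,x}$ are non degenerate in the sense of J. P\'erez and A. Ros \cite{PR}.
\end{corollary}

The formula also gives a general estimate.

\begin{theorem}\label{general}
Let $G$ be a holomorphic map of degree $d\geqslant1$ from a compact Riemann surface of genus $g$ to $S^2$. Then
$$\Ind(G)+\tfrac12\,(\Nul(G)-3)\leqslant 2d+g-1 .$$
A complete embedded minimal surface of finite total curvature, with genus $g$ and $r\geqslant3$ ends, has index at most $3g+2r-4$.
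\end{theorem}

This improves the bound $\Ind(G)\leqslant4d+2g-3$ of Ejiri and Micallef, and Nayatani's bound $\Ind(G)\leqslant 3d+3g-3$ for $d\geqslant2$ (see \cite[\S1]{EM} for both). The second assertion is sharp for $g=1$, $r=3$.

F. Mart\'{\i}n and M. Weber \cite{MW} proved that a complete embedded minimal surface of finite total curvature with genus $g$, three ends and at least $2g+2$ symmetries is similar to some $M_{g,x}$. So Theorems \ref{index} and \ref{nullity} apply to all such surfaces. We do not decide whether the symmetry assumption can be dropped for $g\geqslant2$; it could be if, as conjectured, there are no other examples with three ends. Without it we only obtain the bound $3g+2$ for the index.

\section{Preliminaries}

Let $\Sigma$ be a compact Riemann surface of genus $g$ with a conformal metric. Let $G:\Sigma\to S^2\subset\R^3$ be holomorphic of degree $d\geqslant1$, and let $\gamma$ be its stereographic projection from the north pole. Functions and forms are complex valued, dimensions are complex, and the dot denotes the bilinear product of $\C^3$. We put
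$$Q(u)=\int_\Sigma |du|^2-|dG|^2|u|^2,\qquad N(G)=\ker L_G .$$
The space $L(G)=\{\mathbf a\cdot G:\mathbf a\in\C^3\}$ is contained in $N(G)$.

\begin{lemma}\label{rotation}
Let $G$ be the Gauss map of a complete embedded minimal surface of finite total curvature with at least three ends, placed horizontally. Then $J=(e_3\times X)\cdot G$ belongs to $N(G)$ but not to $L(G)$.
\end{lemma}

\begin{proof}
On a horizontal planar or catenoidal end, $(G_1,G_2)=O(1/|X|)$. So the Jacobi function $J$ is bounded. If $J=\mathbf a\cdot G$, then $\mathbf a$ is real and the Killing field $e_3\times X-\mathbf a$ is tangent to the surface. Its flow consists of conformal automorphisms of $\Sigma$ which fix three points, so it is trivial. This is impossible, since the Killing field vanishes at most on a line.
\end{proof}

Let $\V\subset\Sigma\times\C^3$ be the holomorphic line bundle spanned by
$$\Phi=(1-\gamma^2,\ i(1+\gamma^2),\ 2\gamma),$$
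and by $\gamma^{-2}\Phi$ near the poles of $\gamma$. Its degree is $-2d$. The decomposition $\C^3=\V\oplus\C G\oplus\overline\V$ is orthogonal for the Hermitian product, and $\V\oplus\C G$ is the set of vectors $\mathbf a$ with $\mathbf a\cdot\Phi=0$. Since
$$\db G=\frac{\Phi\,d\bar\gamma}{(1+|\gamma|^2)^2},$$
the form $\db G$ has values in $\V$, and $\partial G$ has values in $\overline\V$.

Let $E$ be the space of smooth $(0,1)$-forms with values in $\V$, modulo the forms $\db v$ with $v$ a smooth section of $\V$. By the Riemann-Roch theorem, $\dim E=2d+g-1$. We set
$$K=\{u\in N(G):\ [u\,\db G]=0\ \hbox{in}\ E\}.$$

For a smooth closed $1$-form $\sigma$ we define
$$h(\sigma)=i\int_\Sigma\sigma\wedge\bar\sigma=\|\sigma^{1,0}\|^2-\|\sigma^{0,1}\|^2 ,$$
summing over the components if $\sigma$ has values in $\C^3$. This is a Hermitian form which depends only on the cohomology class. A meromorphic $1$-form without residues defines a class through its periods, and for such a form $h$ is evaluated on that class. The sign $\sim$ denotes equality of classes.

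Let $Z$ be the space of smooth closed $\C^3$-valued $1$-forms $\xi$ such that $\xi^{0,1}$ has values in $\V$ and $\xi^{1,0}$ has values in $\V\oplus\C G$. It contains $dv$ for every section $v$ of $\V$. We denote by $\Lambda$ its image in $H^1(\Sigma,\C^3)$, and by $\Ind(h)$ the largest dimension of a subspace of $\Lambda$ on which $h$ is negative definite. For $\xi,\xi'\in Z$ the form $\sum_j\xi_j\wedge\xi'_j$ vanishes identically. Hence $\Lambda$ is isotropic for the cup product, and $\Lambda\cap\overline\Lambda$ lies in the kernel of $h|_\Lambda$.

\section{A formula for the index}

To a smooth function $u$ we associate the form $\xi_u=-G\,\partial u-u\,\db G$. Using $\Delta G=-|dG|^2G$, we find
\begin{equation}\label{xiu}
d\xi_u=\tfrac i2\,(L_Gu)\,G\,{\rm dvol},\qquad \xi_u+\overline{\xi_{\bar u}}=-d(uG).
\end{equation}
So if $u\in N(G)$, then $\xi_u\in Z$ and $[\xi_u]\in\Lambda\cap\overline\Lambda$.

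\begin{lemma}
For every smooth function $u$ and every $\xi\in Z$,
\begin{equation}\label{identity}
\tfrac12Q(u)+h(\xi)=\|\xi^{1,0}+G\,\partial u\|^2-\|\xi^{0,1}+u\,\db G\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The form $\xi+d(uG)$ is cohomologous to $\xi$. Its $(1,0)$ and $(0,1)$ parts are the pointwise orthogonal sums
$$(\xi^{1,0}+G\,\partial u)+u\,\partial G,\qquad (\xi^{0,1}+u\,\db G)+G\,\db u .$$
It remains to note that $\|\db u\|^2=\frac12\|du\|^2$ and $\|u\,\partial G\|^2=\frac12\|u\,dG\|^2$.
\end{proof}

\begin{lemma}\label{K}
A function $u\in N(G)$ lies in $K$ if and only if $\xi_u=dv$ for a section $v$ of $\V$. Moreover $K\cap\overline K=L(G)$.
\end{lemma}

\begin{proof}
If $\xi_u=dv$, then $u\,\db G=-\db v$. Conversely, if $u\,\db G=-\db v$, then \eqref{identity} with $\xi=dv$ gives $\partial v=-G\,\partial u$, so $dv=\xi_u$.

If $u,\bar u\in K$, write $\xi_u=dv$ and $\xi_{\bar u}=dv'$. By \eqref{xiu}, $uG+v+\overline{v'}$ is a constant vector $\mathbf a$, and then $u=\mathbf a\cdot G$. Conversely, any constant vector can be written as $\mathbf a=uG+v+\overline{v'}$, with $u=\mathbf a\cdot G$ and $v,v'$ sections of $\V$. The $\V$-component of $\db\mathbf a=0$ is $u\,\db G+\db v=0$. So $L(G)=\overline{L(G)}$ is contained in $K$.
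\end{proof}

\begin{proposition}\label{formula}
We have
$$\Ind(G)+\dim\big(N(G)/K\big)+\Ind(h)=\dim E=2d+g-1 .$$
\end{proposition}

\begin{proof}
Let $W$ be the sum of the negative eigenspaces of $L_G$ and of a complement of $K$ in $N(G)$. Let $Y\subset Z$ be a subspace of dimension $\Ind(h)$ on which $h$ is negative definite. We claim that the map
$$W\oplus Y\to E,\qquad (u,\xi)\mapsto[\xi^{0,1}+u\,\db G]$$
is injective. Suppose that $\xi^{0,1}+u\,\db G=-\db v$. Applying \eqref{identity} to $u$ and $\xi+dv$ gives $\frac12Q(u)+h(\xi)\geqslant0$. This forces $\xi=0$ and $u\in N(G)$. Then $u\in K$, so $u=0$. Hence the left hand side of the formula is at most $\dim E$.

For the opposite inequality we identify $E$ with the space of $\V$-valued $(0,1)$-forms $\tau$ which are $L^2$-orthogonal to all the $\db v$. By Stokes' theorem this condition says that $d\tau$ has no component in $\V$. Since $d\tau$ has values in $\V\oplus\C G$, we can write $d\tau=\frac i2f_\tau G\,{\rm dvol}$. For any smooth function $u'$,
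$$\frac i2\int_\Sigma f_\tau\overline{u'}\,{\rm dvol}=\int_\Sigma\overline{u'}G\cdot d\tau=-\sum_j\int_\Sigma\overline{u'}\,\partial G_j\wedge\tau_j ,$$
which is a constant multiple of $\langle\tau,u'\db G\rangle$.

Let $E'\subset E$ consist of the forms orthogonal to $u'\db G$ for all $u'\in N(G)$. Its codimension is $\dim(N(G)/K)$. For $\tau\in E'$ we can solve $L_Gu=-f_\tau$, with $u$ depending linearly on $\tau$. By \eqref{xiu} the form $\xi=\xi_u+\tau$ lies in $Z$, and \eqref{identity} becomes
$$\tfrac12Q(u)+h(\xi)=-\|\tau\|^2 .$$
So the direct sum of the forms $\frac12Q$ and $h|_\Lambda$ is negative definite on a space of dimension $\dim E'$. Therefore $\Ind(G)+\Ind(h)\geqslant\dim E'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemma \ref{K}, $2\dim K-3\leqslant\Nul(G)$. Hence $\dim(N(G)/K)\geqslant\frac12(\Nul(G)-3)$, and the first assertion follows from Proposition \ref{formula}. For an embedded surface with $r\geqslant3$ ends, $d=g+r-1$ by the Jorge-Meeks formula and $\Nul(G)\geqslant4$ by Lemma \ref{rotation}. So the integer $\Ind(G)$ is at most $2d+g-2=3g+2r-4$.
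\end{proof}

We shall need an equivariant version. Suppose that $R$ is an automorphism of $\Sigma$ of order $k$ with $G\circ R=\mathcal RG$, where $\mathcal R\in SO(3)$. Choose the metric to be $R$-invariant, and put $\epsilon=e^{2\pi i/k}$. A scalar function or form has \emph{mode} $l\in\Z/k\Z$ if $R^*\sigma=\epsilon^l\sigma$. A $\C^3$-valued one has mode $l$ if $R^*\xi=\epsilon^l\mathcal R\xi$. Different modes are orthogonal for $Q$ and $h$, and conjugation changes $l$ into $-l$. All the maps in the proof of Proposition \ref{formula} preserve the mode. So, denoting the part of mode $l$ by a subscript, we have
\begin{equation}\label{modes}
\Ind_l(G)+\dim(N_l/K_l)+\Ind_l(h)=\dim E_l .
\end{equation}

The next lemma produces the classes on which $h$ will be tested. We write $\Psi=\Phi/\gamma$.

\begin{lemma}\label{test}
Let $\mu$ be a meromorphic $1$-form whose poles are simple and lie among the zeros and poles of $\gamma$. Suppose that $\gamma\mu$ and $\gamma^{-1}\mu$ have no residues. Then the class of
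$$\xi=\gamma\,\frac{d\Psi}{d\gamma}\,\mu=\big(-\gamma^{-1}-\gamma,\ i(\gamma-\gamma^{-1}),\ 0\big)\mu$$
lies in $\Lambda$, and $h(\xi)=2h(\gamma\mu)+2h(\gamma^{-1}\mu)$.
\end{lemma}

\begin{proof}
We have $\xi\cdot\Phi=0$, and $\xi$ is holomorphic away from the zeros and poles of $\gamma$. Near a zero write $\gamma^{-1}\mu=df$. Then $f\gamma$ is holomorphic, and so is $\xi+d(f\Phi)$. In the same way, near a pole write $\gamma\mu=df$; then $\xi-d(f\gamma^{-2}\Phi)$ is holomorphic. Multiplying $f$ by a cut-off function at each of these points, we obtain an element of $Z$ with the same periods as $\xi$. The value of $h$ follows from $\xi_1\pm i\xi_2=-2\gamma^{\pm1}\mu$.
\end{proof}

\section{The Hoffman-Meeks surfaces}

We fix $g\geqslant1$ and $x\geqslant1$, and define $\alpha\in(0,\pi/2]$ and the other constants by
$$k=g+1,\quad s=\frac1k,\quad c=\frac1{1-s},\quad t=\frac1x=\tan\frac\alpha2,\quad \beta=\cot\alpha=\frac{x-t}2 .$$
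Let $\Sigma$ be the compact Riemann surface of genus $g$ given by
$$w^k=U(z),\qquad U(z)=z-z^{-1}-2\beta=\frac{(z-x)(z+t)}z .$$
It is totally ramified over $z=0,x,-t,\infty$, at points which we call $P_0,P_+,P_-,P_\infty$. After a change of variables and a similarity, the Weierstrass data of $M_{g,x}=\Sigma\setminus\{P_+,P_-,P_\infty\}$ in \cite[\S4]{HK} are
$$\gamma=\frac{\rho\,zw}{1+mz},\qquad \mu_0=\frac{(1+mz)\,dz}{zU},\qquad X={\rm Re}\int_{P_0}\tfrac12\Psi\mu_0 .$$
The constants $m\in\R$ and $\rho>0$ are chosen so that the horizontal periods vanish, that is
\begin{equation}\label{period}
\gamma\mu_0\sim\overline{\gamma^{-1}\mu_0}.
\end{equation}
This is all we need to know about them. The zero divisor of $\gamma$ is $P_++P_-+(k-1)P_0$. Its polar divisor is $P_\infty$ plus the pull-back of the point $z=-1/m$, which is $kP_\infty$ if $m=0$. Thus $d=k+1$.

The automorphism $R(z,w)=(z,\epsilon w)$ induces the rotation $\mathcal R$ by $2\pi/k$ about the vertical axis. The maps $G$ and $\Psi$ have mode $0$, while $\gamma$ has mode $1$. The map $(z,w)\mapsto(\bar z,\bar w)$ induces the reflection in the plane $x_2=0$.

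For $\nu\in s\Z$ we write $U^\nu$ for $w^{k\nu}$. We consider the following forms of mode $k\nu$:
$$\omega_\nu=U^{\nu-1}dz,\qquad \eta_\nu=U^{\nu-1}\frac{dz}z,\qquad \omega'_\nu=U^{\nu-1}\frac{dz}{z^2}.$$
Their poles are fixed points of $R$, so they have no residues when $\nu\notin\Z$. In that case $\omega'_\nu\sim-\omega_\nu$, because $d(U^\nu)=\nu(\omega_\nu+\omega'_\nu)$. Let $H_\nu\subset H^1(\Sigma,\C)$ be the space of classes of mode $k\nu$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{periods}
Let $\nu\in s\Z\cap(0,1)$, $n=\nu(1-\nu)$ and $\kappa=2/\sin\alpha$. The space $H_\nu$ has dimension $2$. It has linear coordinates $A,B$ with the following properties.
\begin{enumerate}
\item $A(\bar\sigma)=\overline{A(\sigma)}$ and $B(\bar\sigma)=-\overline{B(\sigma)}$, where $\bar\sigma\in H_{1-\nu}$.
\item If $A(\sigma)$ and $B(\sigma)$ are real, then $h(\sigma)=h_\nu A(\sigma)B(\sigma)$, with a constant $h_\nu=h_{1-\nu}>0$.
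\item There are numbers $\lambda_\nu=\lambda_{1-\nu}$ and $\lambda^*_\nu=\lambda^*_{1-\nu}$ such that
$$(A,B)(\eta_\nu)=\kappa^{\nu-1}(1,1),\qquad (A,B)(\omega_\nu)=\kappa^{\nu-1}(1-\nu)(-\lambda_\nu,\lambda^*_\nu).$$
\item $t(1+t^2)^{-n}\leqslant\lambda_\nu\leqslant t$ and $t^{-1}(1+t^{-2})^{-n}\leqslant\lambda^*_\nu\leqslant t^{-1}$.
\end{enumerate}
\end{lemma}

We introduce the notation
$$a=(1-s)\lambda_s,\qquad b=(1-s)\lambda_s^*,\qquad \hat\eta=\eta_{1-s},\qquad \hat\omega=\frac{1-s}s\,\omega_{1-s},$$
$$\theta=\alpha+2\arctan m,\qquad C=\frac{(1+m^2)\sin\alpha}2,\qquad D=\frac cC-\sin\theta .$$
By (3), the coordinates of $\hat\eta$ and $\hat\omega$ are $\kappa^{-s}(1,1)$ and $\kappa^{-s}(-a,b)$. By (4) and Bernoulli's inequality,
\begin{equation}\label{ab}
\frac ct\leqslant\frac1a\leqslant\frac ct+st,\qquad ct\leqslant\frac1b\leqslant ct+\frac st .
\end{equation}

\begin{lemma}\label{reduction}
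We have $\gamma\mu_0=\rho\,\omega_s$, $\gamma\mu_0/z=\rho\,\eta_s$ and
$$\rho\gamma^{-1}\mu_0\sim-C(\sin\theta\,\hat\eta+\cos\theta\,\hat\omega),\qquad \rho\gamma^{-1}\mu_0/z\sim C(\cos\theta\,\hat\eta+D\,\hat\omega).$$
\end{lemma}

\begin{proposition}\label{m}
We have $0<\theta<\pi$ and, with $T=\tan(\theta/2)$,
\begin{equation}\label{T}
\frac1T-T=2\cot\theta=\frac1a-\frac1b .
\end{equation}
Moreover $|m|\leqslant st$.
\end{proposition}

\begin{proof}
Put $y=\rho^2\kappa^{2s-1}/C>0$. In the coordinates $A,B$, condition \eqref{period} reads
\begin{equation}\label{y}
y=\frac{\sin\theta}a-\cos\theta=\frac{\sin\theta}b+\cos\theta .
\end{equation}
Adding the two expressions shows that $\sin\theta>0$. As $-\pi<\theta<3\pi/2$, this means $0<\theta<\pi$. Subtracting them gives \eqref{T}.

We now use \eqref{ab}, together with $t\leqslant1$ and $c=1+s+s^2c$:
$$\frac1a-\frac1b\leqslant\frac ct-(c-s)t\leqslant\frac1{(1-s)t}-(1-s)t,$$
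$$\frac1a-\frac1b\geqslant\frac{c-s}t-ct=\frac1t-(1+s)t+s^2c\Big(\frac1t-t\Big)\geqslant\frac1{(1+s)t}-(1+s)t .$$
Since $1/T-T$ is decreasing in $T>0$, it follows that $|T-t|\leqslant st$. Finally $m=(T-t)/(1+tT)$.
\end{proof}

In particular $-1/m$ lies outside the interval $[-x,x]$.

\begin{lemma}\label{dimensions}
We have $\dim E_0=4$, $\dim E_1=2$, and $\dim E_l=3$ for $2\leqslant l\leqslant k-1$.
\end{lemma}

\begin{proof}
The meromorphic section $\Psi$ of $\V$ has no zeros. Its polar divisor is the sum of the zero and polar divisors of $\gamma$. By Serre duality, $E_l$ is dual to the space of meromorphic $1$-forms of mode $-l$ whose poles are bounded by this divisor. For $l=0$, $l=1$ and $2\leqslant l\leqslant k-1$ these forms are, respectively,
$$\frac{p_3(z)\,dz}{z^2U(1+mz)},\qquad \frac{p_1(z)\,dz}{wz(1+mz)},\qquad \frac{p_2(z)\,dz}{w^lz^2(1+mz)},$$
where $p_j$ is any polynomial of degree at most $j$. This description is also valid for $m=0$.
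\end{proof}

\section{The sign of the Hermitian form}

Both propositions of this section use Lemma \ref{test}. Note that the class given there has the same mode as $\mu$.

\begin{proposition}\label{negative}
If $2\leqslant l\leqslant k-1$, then $\Ind_l(h)\geqslant1$.
\end{proposition}

\begin{proof}
Put $\nu=(l+1)s\leqslant1$ and $\nu'=(l-1)s>0$, and let
$$\mu=\frac{w^l(r_0+r_1z)\,dz}{zU(1+mz)},$$
where
$$r_0=\nu+2\beta m-(2-\nu)m^2,\qquad r_1=-m(1-\nu)(1+m^2).$$
If $m=0$ this form is holomorphic. Otherwise its only possible poles are simple and lie over $z=-1/m$. Comparing coefficients, one checks that
$$z(r_0+r_1z)=(1+mz)^2\big(\nu z-m(1-\nu)\big)-m\big(\nu(z^2+1)(1+mz)+zU\big).$$
Multiplying this identity by $U^{\nu-1}z^{-1}(1+mz)^{-2}dz$, we get
$$\rho^{-1}\gamma\mu=\nu\,\omega_\nu-m(1-\nu)\,\eta_\nu-m\,d\Big(\frac{zU^\nu}{1+mz}\Big).$$
Directly from the definitions,
$$\rho\gamma^{-1}\mu=r_0\,\omega'_{\nu'}+r_1\,\eta_{\nu'}\sim-r_0\,\omega_{\nu'}+r_1\,\eta_{\nu'} .$$
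If $\nu=1$ the form $\gamma\mu$ is exact. In all cases neither form has residues, so Lemma \ref{test} applies. We show that $h(\gamma\mu)\leqslant0$ and $h(\gamma^{-1}\mu)<0$.

Let $\nu''\in s\Z\cap(0,1)$. Since $t\leqslant1$ and $\nu''(1-\nu'')\leqslant\frac14$, part (4) of Lemma \ref{periods} shows that $\lambda_{\nu''}$ and $\lambda^*_{\nu''}$ are at least $2^{-1/4}t>\frac45t$. By parts (2) and (3), for real $p\neq0$ and $q$,
\begin{equation}\label{criterion}
|q|\leqslant\tfrac45(1-\nu'')\,t\,|p|\quad\Longrightarrow\quad h(p\,\omega_{\nu''}+q\,\eta_{\nu''})<0 .
\end{equation}

If $\nu=1$, then $h(\gamma\mu)=0$. If $\nu<1$, then $|m|\leqslant st\leqslant\frac13\nu t$, and \eqref{criterion} gives $h(\gamma\mu)<0$. For the other form we use $|m|\leqslant st$, $2\beta=t^{-1}-t$ and $s\leqslant\frac12$:
$$r_0\geqslant\nu-s(1-t^2)-2s^2t^2\geqslant\nu-s\geqslant2s,$$
$$|r_1|\leqslant\tfrac54(1-\nu)\,st\leqslant\tfrac58(1-\nu')\,t\,r_0 .$$
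So \eqref{criterion} gives $h(\gamma^{-1}\mu)<0$.
\end{proof}

\begin{proposition}\label{positive}
The space $\Lambda_0$ contains a class on which $h$ is positive.
\end{proposition}

\begin{proof}
The form $\mu=\mu_0/z$ has mode $0$, and its only poles are simple ones at $P_0$ and $P_\pm$. The forms $\gamma^{\pm1}\mu$ have modes $\pm1$ and have poles only at fixed points of $R$. So they have no residues, and Lemma \ref{test} applies. By Lemmas \ref{periods} and \ref{reduction},
$$h(\gamma\mu)+h(\gamma^{-1}\mu)=h_s\,\rho^{-2}C^2\kappa^{-2s}\,\big(y^2+(\cos\theta-aD)(\cos\theta+bD)\big).$$
From \eqref{y} and \eqref{T} we get $y^2=\sin^2\theta/(ab)+\cos^2\theta$ and $b-a=2ab\cot\theta$. Hence the last factor equals
$$\sin\theta\,\big(\sin\theta+abD\big)\Big(\frac1{ab}+2\cot^2\theta-\frac D{\sin\theta}\Big).$$

By \eqref{ab}, $1/(ab)\geqslant c^2>1$. Therefore
$$\sin\theta+abD=(1-ab)\sin\theta+abc/C>0 .$$
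It remains to treat the third factor. By \eqref{T}, twice this factor is
$$2+\frac1{a^2}+\frac1{b^2}-\frac{2c}{C\sin\theta}.$$
Since $1+m^2=(1+t^2)(1+T^2)/(1+tT)^2$, we have $C\sin\theta=2tT/(1+tT)^2$. Using \eqref{ab} and \eqref{T}, we obtain
\begin{align*}
\frac{2c}{C\sin\theta}&=2c+\frac c{tT}+ctT\leqslant2c+\frac1{aT}+\frac Tb\\
&\leqslant2c+\frac12\Big(\frac1{a^2}+\frac1{b^2}+\frac1{T^2}+T^2\Big)
=2c+1-\frac1{ab}+\frac1{a^2}+\frac1{b^2}\\
&\leqslant2-(c-1)^2+\frac1{a^2}+\frac1{b^2}.
\end{align*}
As $c>1$, the third factor is positive too.
\end{proof}

\section{The index and the nullity of the Hoffman-Meeks surfaces}

The function $J$ of Lemma \ref{rotation} is invariant under $R$ and odd under the reflection. So it is a function of $z$ which vanishes on the extended real axis.

\begin{proposition}\label{nonzero}
If $l\neq0$, then $\Ind_l(G)=2$ and $N_l\subset L(G)$.
\end{proposition}

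\begin{proof}
The preimage in $\Sigma$ of each of the half-planes $\pm\,{\rm Im}\,z>0$ consists of $k$ disjoint discs $R^j(\Omega_\pm)$. Define $u_\pm$ to be $\epsilon^{lj}J$ on $R^j(\Omega_\pm)$ and $0$ elsewhere. These are two independent Lipschitz functions of mode $l$. By Green's formula, $Q$ vanishes on their span.

If $\Ind_l(G)\leqslant1$, some non zero $u$ in this span is orthogonal to all the negative eigenfunctions. Since $Q(u)=0$, it belongs to $N(G)$. It is a multiple of $J$ on $\Omega_+$, hence on $\Sigma$ by unique continuation. This is impossible because $J$ has mode $0$. So $\Ind_l(G)\geqslant2$.

On the other hand, Lemma \ref{dimensions} and Proposition \ref{negative} give $\dim E_l-\Ind_l(h)\leqslant2$. By \eqref{modes}, $\Ind_l(G)=2$ and $N_l=K_l$. The same holds for $-l$, and $\overline{N_l}=N_{-l}$. Hence $N_l\subset K\cap\overline K=L(G)$.
\end{proof}

\begin{proposition}\label{zero}
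We have $\Ind_0(G)=3$, and $N_0$ is spanned by $G_3$ and $J$.
\end{proposition}

\begin{proof}
We first show that if $u\in N_0$ and $\xi_u$ is exact, then $u\in L(G)$. Write $\xi_u=dV$ with $V$ of mode $0$, and let $F=V\cdot\Psi$. Since $\xi_u\cdot\Psi=0$, we have $dF=V\cdot d\Psi$. So $F$ is an $R$-invariant meromorphic function with poles bounded by those of $\Psi$. As a function of $z$ it therefore has at most a simple pole, at $-1/m$ (at $\infty$ if $m=0$). Thus it is either constant or a M\"obius transformation.

The function $|\gamma|$ is finite on the segment $0\leqslant z\leqslant x$ and vanishes at its endpoints. At its maximum the real rational function $d\log\gamma/dz$ vanishes, and hence so does $dF/dz$. So $F$ is constant. Subtracting $\frac12Fe_3$ from $V$, we can assume that $V\cdot\Psi=0$ and $V\cdot d\Psi=0$. Then $V$ is a section of $\V$, and $u\in K$. By \eqref{xiu} the form $\xi_{\bar u}$ is also exact, so $\bar u\in K$. Lemma \ref{K} now gives $u\in L(G)$.

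The elements of $L(G)$ of mode $0$ are the multiples of $G_3$. So $u\mapsto[\xi_u]$ embeds $N_0/\C G_3$ in the kernel of $h|_{\Lambda_0}$. In particular $[\xi_J]$ is a non zero element of this kernel.

Since $\Sigma/\langle R\rangle$ is a sphere, the map $\xi\mapsto(\xi_1+i\xi_2,\xi_1-i\xi_2)$ identifies the part of mode $0$ of $H^1(\Sigma,\C^3)$ with $H_s\oplus H_{1-s}$. This space has dimension $4$ and the cup product is non degenerate on it. As $\Lambda_0$ is isotropic, $\dim\Lambda_0\leqslant2$. So $\Lambda_0$ is spanned by $[\xi_J]$ and the class of Proposition \ref{positive}.

It follows that $\Ind_0(h)=0$ and that the kernel of $h|_{\Lambda_0}$ is a line. Hence $N_0$ is spanned by $G_3$ and $J$. The function $J$ is real and is not in $L(G)$, so $K_0=\C G_3$ by Lemma \ref{K}. Now \eqref{modes} gives $\Ind_0(G)=4-1=3$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{index} and \ref{nullity}]
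Summing over the modes, Propositions \ref{nonzero} and \ref{zero} give $\Ind(G)=3+2(k-1)=2g+3$ and $N(G)=L(G)\oplus\C J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nondeg}]
A surface with $r$ horizontal ends is non degenerate when its Jacobi functions of at most logarithmic growth form a space of dimension $r+3$ \cite{PR}. By the Fredholm alternative, there is such a function with logarithmic coefficients $a_j$ at the ends $P_j$ if and only if $\sum_ja_ju(P_j)=0$ for all $u\in N(G)$. Here $G_1$, $G_2$ and $J$ vanish at the three ends, while $G_3=\pm1$ there. So this is a single linear condition, and the dimension is $4+2=6$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{periods}}
Let $I$ be the lift of $[x,+\infty]$ on which $w\geqslant0$. Let $I'$ be the lift of $[0,x]$ on which $\arg w=\pi s$. For a smooth closed form $\sigma$ of mode $k\nu$ we set
$$A_0(\sigma)=\int_I\sigma,\qquad B_0(\sigma)=-e^{-i\pi\nu}\int_{I'}\sigma .$$
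A function of this mode vanishes at the fixed points of $R$, so these numbers depend only on the class of $\sigma$. The same integrals compute them for a meromorphic form of this mode which has no residues and no pole on the closed arc in question. Property (1) holds for $A_0$ and $B_0$.

The set where $U\in[0,+\infty]$ consists of the arcs $[-t,0]$ and $[x,+\infty]$. The preimage in $\Sigma$ of its complement is a union of $k$ disjoint annuli. Let $\chi$ be a smooth real function of $z$ which is $0$ near one arc and $1$ near the other. Multiplying $d\chi$ by a suitable root of unity on each annulus, we get a closed form of mode $k\nu$ with $h=0$, $A_0=0$ and $B_0\neq0$. Starting from the set where $U\in[-\infty,0]$, we get one with $h=0$, $B_0=0$ and $A_0\neq0$.

There are $k-1$ values of $\nu$, and $\dim H^1(\Sigma,\C)=2(k-1)$. So these two forms are a basis of $H_\nu$. When $A_0$ and $B_0$ are real, $h$ is therefore a fixed real multiple of $A_0B_0$.

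On $I$ we substitute $U=\kappa v$ and put $Y=(1+2v\cos\alpha+v^2)^{1/2}$. Then $dz/z=dv/Y$ and $1/z=(Y-v-\cos\alpha)/\sin\alpha$. Let
$$f(\alpha)=\int_0^\infty\frac{v^{\nu-1}\,dv}Y=\frac\pi{\sin\pi\nu}\,P_{-\nu}(\cos\alpha),\qquad0\leqslant\alpha<\pi,$$
where $P_{-\nu}$ is the Legendre function. The substitution $v\mapsto1/v$ shows that $f$ is the same for $\nu$ and $1-\nu$. We get $A_0(\eta_\nu)=\kappa^{\nu-1}f(\alpha)$. Integrating by parts,
\begin{align*}
A_0(\omega'_\nu)&=\frac{\kappa^{\nu-1}}{\sin\alpha}\int_0^\infty v^{\nu-1}\Big(1-\frac{v+\cos\alpha}Y\Big)dv\\
&=\frac{\kappa^{\nu-1}\sin\alpha}\nu\int_0^\infty\frac{v^\nu\,dv}{Y^3}=\frac{\kappa^{\nu-1}}\nu f'(\alpha).
\end{align*}
On $I'$ we have $-e^{-i\pi\nu}U^{\nu-1}=|U|^{\nu-1}$. The substitution $z\mapsto1/z$ turns the integrals of $\eta_\nu$ and $\omega_\nu$ into the two above, with $\pi-\alpha$ in place of $\alpha$:
$$B_0(\eta_\nu)=\kappa^{\nu-1}f(\pi-\alpha),\qquad B_0(\omega_\nu)=\frac{\kappa^{\nu-1}}\nu f'(\pi-\alpha).$$
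We now define
$$A=\frac{A_0}{f(\alpha)},\quad B=\frac{B_0}{f(\pi-\alpha)},\quad \lambda_\nu=\frac{f'(\alpha)}{nf(\alpha)},\quad \lambda_\nu^*=\frac{f'(\pi-\alpha)}{nf(\pi-\alpha)} .$$
Properties (1) and (3) follow. The constant $h_\nu$ in (2) is positive because $\eta_\nu$ is holomorphic. The equality $h_\nu=h_{1-\nu}$ follows from (1) and $h(\bar\sigma)=-h(\sigma)$.

Finally, the Legendre equation $(f'\sin\alpha)'=nf\sin\alpha$ gives, for $0<\alpha<\pi$,
$$\frac{f'(\alpha)}{nf(\alpha)}=\frac1{\sin\alpha}\int_0^\alpha\frac{f(\varphi)}{f(\alpha)}\sin\varphi\,d\varphi .$$
Since $f$ is positive and increasing, this quantity lies between $\tan(\alpha/2)f(0)/f(\alpha)$ and $\tan(\alpha/2)$. Integrating the upper bound gives $f(\alpha)/f(0)\leqslant(1+\tan^2(\alpha/2))^n$. Applying these estimates at $\alpha$ and at $\pi-\alpha$ proves (4). \qed

\subsection{Proof of Lemma \ref{reduction}}
The first two equalities are immediate. For the others we use the identities
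$$\eta_{\nu+1}=\omega_\nu-\omega'_\nu-2\beta\eta_\nu,\qquad d(zU^\nu)=(1+\nu)\,\omega_{\nu+1}+2\nu(\beta\omega_\nu+\eta_\nu).$$
For $\nu=-s$ they give $\hat\eta\sim2(\omega_{-s}-\beta\eta_{-s})$ and $\hat\omega\sim2(\beta\omega_{-s}+\eta_{-s})$. Equivalently,
$$\omega_{-s}\sim\frac{\sin\alpha}2(\sin\alpha\,\hat\eta+\cos\alpha\,\hat\omega),\qquad \eta_{-s}\sim\frac{\sin\alpha}2(\sin\alpha\,\hat\omega-\cos\alpha\,\hat\eta).$$
Now
$$\rho\gamma^{-1}\mu_0=U^{-s-1}(z^{-1}+m)^2dz\sim(m^2-1)\,\omega_{-s}+2m\,\eta_{-s}.$$
Using $z^{-3}=z^{-1}-2\beta z^{-2}-Uz^{-2}$, we also find
$$\rho\gamma^{-1}\mu_0/z\sim(1+m^2)\,\eta_{-s}+2(\beta-m)\,\omega_{-s}+(c-1)\,\hat\omega .$$
We substitute the expressions of $\omega_{-s}$ and $\eta_{-s}$, and use
\begin{align*}
(1+m^2)\cos\theta&=(1-m^2)\cos\alpha-2m\sin\alpha,\\
(1+m^2)\sin\theta&=(1-m^2)\sin\alpha+2m\cos\alpha .
\end{align*}
The first class becomes $-C\sin\theta\,\hat\eta-C\cos\theta\,\hat\omega$. The second becomes $C\cos\theta\,\hat\eta+(c-C\sin\theta)\,\hat\omega$, as claimed. \qed

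\end{document}
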